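\documentclass[10pt,a4paper]{amsart}

\usepackage{amsfonts,amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\title[Almost commensurability of Anosov flows]{A note on Birkhoff sections with prescribed stretch factor, with an application to commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{{\rm tr}}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\begin{document}

\begin{abstract}
We prove that a transitive Anosov flow in dimension three with orientable invariant bundles has a Birkhoff section with the same stretch factor as the cat map. Away from finitely many periodic orbits, the flow is then a finite cover of the suspension of the cat map. In particular, all transitive Anosov flows on closed $3$-manifolds are almost commensurable.
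\end{abstract}

\maketitle

\section{Introduction}

Let $\phi^t$ be a smooth transitive Anosov flow on a closed connected $3$-manifold~$M$. Fried~\cite{fried83} showed that, once finitely many periodic orbits are deleted, $\phi^t$ becomes the suspension of a pseudo-Anosov map of a punctured surface. There are infinitely many ways of doing this, and one would like to know how simple the map can be made. Schwartzman-Fried-Sullivan theory~\cite{schwartzman,fried82,sullivan}, in the form developed by Hryniewicz~\cite{hry}, turns this into a question about cohomology. One prescribes a link of periodic orbits and a class in its complement, and a section in that class exists as soon as the class is positive on all invariant measures. We use this freedom to prescribe the stretch factor.

\begin{definition}
A {\it Birkhoff section} is a compact connected immersed surface whose interior is embedded and transverse to the flow, whose boundary covers a link of periodic orbits disjoint from the interior, and which meets every orbit segment of some fixed length.
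\end{definition}

\begin{remark}\label{rmk_fried}
We always take sections which, along the boundary, are transverse to the linearized flow on normal rays. By~\cite{fried83} such sections exist, and after each boundary circle is collapsed to a point the return map is conjugate to a pseudo-Anosov homeomorphism $f$ of a closed surface. Anosov maps of the torus count as pseudo-Anosov. The {\it stretch factor} of the section is that of~$f$. If the stable and unstable bundles of $\phi^t$ are orientable, then the invariant foliations of $f$ are orientable and $f$ preserves their orientations.
\end{remark}

Fried asked whether a section of genus one can always be found. Ghys proposed to compare Anosov flows up to deleting periodic orbits, and also up to deleting periodic orbits and taking finite covers; see~\cite{dehornoy,DS}. The second relation is the subject of this note.

\begin{definition}
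{\it Almost commensurability} is the equivalence relation on $3$-dimensional flows generated by orbit equivalence, deletion of finitely many periodic orbits, and passage to a finite cover.
\end{definition}

The problem is to decide whether the transitive Anosov flows form a single class. For $P\in SL(2,\Z)$ we write $M_P$ for the mapping torus of $P:\T^2\to\T^2$, equipped with its suspension flow.

\begin{theorem}\label{thm_main}
Assume that the stable and unstable bundles of $\phi^t$ are orientable. Let $P\in SL(2,\Z)$ have trace greater than $2$, and let $\lambda>1$ be its leading eigenvalue. Then the following hold.
\begin{itemize}
\item[(i)] $\phi^t$ has a Birkhoff section with stretch factor $\lambda$.
\item[(ii)] There are links of periodic orbits $L\subset M$ and $L_P\subset M_P$, and a finite covering $M\setminus L\to M_P\setminus L_P$ which maps oriented orbits to oriented orbits.
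\end{itemize}
\end{theorem}

\begin{corollary}\label{cor_main}
Any two transitive Anosov flows on closed connected $3$-manifolds are almost commensurable. If their invariant bundles are orientable, then one can delete finitely many periodic orbits from each so that the resulting flows have a common finite cover.
\end{corollary}

To our knowledge, this was known only for special families. Dehornoy~\cite{dehornoy} proved that suspensions of hyperbolic toral automorphisms and geodesic flows of hyperbolic $2$-orbifolds are all almost commensurable. For such algebraic flows Minakawa, and Dehornoy and Shannon~\cite{DS}, obtained equivalences that use no covers. Tsang~\cite{tsang_genus} found genus one sections for totally periodic flows and for flows with a return map of Penner type. The most recent general result we know is due to Barthelm\'e, Salmoiraghi and Tsang~\cite{BST}. They connect all transitive Anosov flows with orientable foliations by Goodman surgeries and a further operation, called bicontact padding. Corollary~\ref{cor_main} applies to all transitive Anosov flows and uses no further operation.

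We do not settle the genus one question. The covering in (ii) is a covering of link complements, and we do not claim that it has degree one, or that it extends to a covering of closed manifolds.

The proof starts from any Birkhoff section and modifies its cohomology class along a string of periodic orbits in a horseshoe. The coefficients have both signs, so the usual cut-and-paste of transverse surfaces does not produce the new section, and we obtain it from positivity on invariant measures. The stretch factor solves an equation $\Phi=G$, where $G$ does not depend on the modification and $\Phi$ is explicit. Lengthening the string by one orbit adds $1/(\lambda^D+\lambda^{-D}-2)$ to $\Phi$, and the integer $D$ is at our disposal. When $\lambda$ is quadratic this is enough to solve the equation exactly. \\

\noindent {\it Sources of the ideas.} The passage from invariant measures to sections is taken from~\cite{hry}. The $2$-chains of Lemma~\ref{lemma_chains} are variants of Fried's pairs of pants~\cite{fried83}, and their intersection numbers are linking numbers in the Lorenz template~\cite{BW}. Lengthening the string is close in spirit to the moves in~\cite{DS} and~\cite{tsang_surgery}. Prescribing an entropy through a positive eigenvector goes back at least to Lind~\cite{lind}. The step from (i) to (ii) is essentially a theorem of Franks and Rykken~\cite{FR}.

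\section{Intersection numbers and transfer matrices}

From now on the invariant bundles are oriented, and hence so is $M$. Periodic orbits are taken with their primitive period $T(\delta)$.

\subsection{Intersection numbers}

Let $L$ be a link of periodic orbits, and let $D_L$ be the compact manifold obtained by blowing up each component to a boundary torus. The generator $X$ of the flow extends smoothly to $D_L$. Represent $y\in H^1(M\setminus L;\R)$ by a closed $1$-form $\omega$ on $D_L$. For an invariant Borel probability measure $\mu$ on $D_L$ set $\mu\cdot y=\int\omega(X)\,d\mu$. All such measures on a given boundary torus give the same value, which is a positive multiple of the rotation number of that orbit relative to $y$; see~\cite[Section~3]{hry}. Thus $\mu\cdot y$ depends only on the push-forward of $\mu$ to $M$.

\begin{theorem}[\cite{fried82,hry,CDHR}]\label{thm_SFS}
Let $y\in H^1(M\setminus L;\Z)$ be primitive, and non-zero on the meridian of each component of $L$. If $\mu\cdot y>0$ for every invariant probability measure $\mu$ on $D_L$, then $L$ bounds a Birkhoff section dual to $y$.
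\end{theorem}

In~\cite{hry} this is proved for the class of a Seifert surface, and~\cite{CDHR} allows arbitrary boundary multiplicities. The mechanism is the same. The Hahn-Banach theorem gives a closed representative $\omega$ of $y$ with $\omega(X)>0$ on $D_L$. Integrating $\omega$ gives a fibration $D_L\to\R/\Z$, whose fibres are connected because $y$ is primitive. The section is obtained by blowing a fibre down.

\begin{lemma}\label{lemma_measures}
Suppose that there is $c>0$ such that $y(\delta)\geq c\,T(\delta)$ for all but finitely many periodic orbits $\delta\subset M\setminus L$. Then $\mu\cdot y\geq c$ for every invariant probability measure $\mu$ on $D_L$.
\end{lemma}

\begin{proof}
Measures carried by single periodic orbits are dense among the invariant probability measures on $M$, see~\cite{sigmund}. The latter set is convex and not a point, so it has no isolated points, and density persists when finitely many orbits are discarded. Hence the push-forward of $\mu$ is the limit of measures carried by orbits $\delta_n\subset M\setminus L$ with $y(\delta_n)\geq c\,T(\delta_n)$. A subsequence converges on $D_L$ to a measure $\mu'$ with the same push-forward as $\mu$. Therefore $\mu\cdot y=\mu'\cdot y=\lim y(\delta_n)/T(\delta_n)\geq c$.
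\end{proof}

\subsection{A family of classes}\label{ssec_classes}

Fix a Birkhoff section with boundary link $L_0$, dual class $y_*\in H^1(M\setminus L_0;\Z)$ and collapsed return map $f_0$. Since return times are bounded,
\begin{equation}\label{base_positive}
y_*(\delta)\geq c_0T(\delta)
\end{equation}
for some $c_0>0$ and all periodic orbits $\delta\subset M\setminus L_0$. We put $y_0=Ky_*$, where $K$ is a large integer to be chosen in Lemma~\ref{lemma_outer}.

Take a Markov partition for $f_0$, see~\cite{FLP}. Its transition graph is strongly connected, and its primitive cycles correspond bijectively to the periodic orbits of $f_0$, up to finitely many exceptions on either side. After refining, we find a rectangle $R$ which misses the collapsed boundary points and also misses some periodic orbit. Identify $R$ with $[0,1]^2$, with unstable coordinate $x$ and stable coordinate $s$.

A {\it letter} is a loop in the transition graph which starts and ends at $R$ and does not visit $R$ in between. There are infinitely many letters. The {\it weight} $w(\ell)$ of a letter $\ell$ is $K$ times its length. Each letter determines a vertical strip of $R$, which the first return map $g_\ell$ sends affinely onto a horizontal strip. By orientability, $g_\ell$ is increasing in both coordinates. We write $\ell(s)$ for the second coordinate of $g_\ell(x,s)$. The vertical strips of different letters have disjoint interiors, and so do the horizontal strips.

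Choose two letters $A,B$ whose fixed points $(x_A,s_A)$ and $(x_B,s_B)$ lie on orbits $\gamma_A,\gamma_B$ that avoid the boundary of the partition. Exchanging the names and reversing the $s$-axis if necessary, we arrange that $x_A<x_B$ and $s_A<s_B$. Set
\[
a=w(A),\qquad b=w(B).
\]
The vertical strips of $A$ and $B$ do not touch the vertical sides of $R$, and almost every point of $R$ returns to $R$. Hence there are letters to the left of $A$ and letters to the right of $B$.

For $j\geq1$ let $\gamma_j$ be the periodic orbit with itinerary $A^jB$. Let $\eta_j$ be its $s$-coordinate just after the letter $B$, and let $\xi_j=A^j(\eta_j)$, so that $B(\xi_j)=\eta_j$. The $\xi_j$ are heights in the horizontal strip of $A$, and the $\eta_j$ are heights in that of $B$. Since $A(\eta_{j+1})<\eta_j$ we have $\xi_{j+1}<\xi_j$, and so
\[
s_A<\dots<\xi_2<\xi_1<\dots<\eta_2<\eta_1<s_B .
\]

\begin{lemma}\label{lemma_chains}
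For each $j\geq1$ there is an integral class $y_j$ on $M\setminus(\gamma_A\cup\gamma_B\cup\gamma_j)$ with the following properties. It takes the value $\pm1$ on the meridian of $\gamma_j$. On any periodic orbit $\delta\neq\gamma_A,\gamma_B,\gamma_j$ its value is the number of points of $\delta$ in the rectangle $(x_A,x_B)\times(\xi_j,\eta_j)\subset R$.
\end{lemma}

\begin{proof}
Let $p$ be one of the $j+1$ points of $\gamma_j\cap R$, and let $\ell\in\{A,B\}$ be its next letter. Join $(x_\ell,s_\ell)$ to $p$ by a vertical segment followed by a horizontal one. This path lies in the vertical strip of $\ell$. Flow it until it returns to $R$, where it arrives as the path of the same shape from $(x_\ell,s_\ell)$ to $g_\ell(p)$.

The sum of the $j+1$ swept surfaces is a $2$-chain, whose boundary consists of $\pm(\gamma_j-j\gamma_A-\gamma_B)$ and a $1$-cycle in $R$. At a point of $\gamma_j\cap R$ whose previous and next letters agree, the arriving and departing paths cancel. The two remaining points have heights $\eta_j$ and $\xi_j$, and their paths add up to the boundary of $[x_A,x_B]\times[\xi_j,\eta_j]$. Fill in this rectangle, and orient the resulting chain so that the flow crosses the rectangle positively. Let $y_j$ be the intersection number with this chain. The swept surfaces and the sides of the rectangle lie in weak stable or unstable leaves of $\gamma_A,\gamma_B,\gamma_j$, which no other periodic orbit meets. The lemma follows.
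\end{proof}

Now let $d=(d_0,d_1,\dots,d_J)$ be any sequence of positive integers with $d_0=b$ and $J\geq1$. Put $d_{J+1}=d_J+a$ and
\[
\nu_l=d_{l+1}-d_l-a\quad(0\leq l\leq J),\qquad n_j=\nu_{j-1}-\nu_j\quad(1\leq j\leq J).
\]
Note that $\nu_J=0$ and $n_j=2d_j-d_{j-1}-d_{j+1}$. We study the class
\begin{equation}\label{def_y}
y=y_0+\sum_{j=1}^Jn_jy_j .
\end{equation}
It is defined away from $L_0$, $\gamma_A$, $\gamma_B$ and $\gamma_1,\dots,\gamma_J$. It extends across those orbits on whose meridians it vanishes, and we let $L$ be the union of the others. Its value on the meridian of $\gamma_j$ is $\pm n_j$, so $y$ is primitive if some $n_j$ equals $\pm1$. Define
\[
h(s)=\sum_{j=1}^Jn_j\mathbf 1_{(\xi_j,\eta_j)}(s).
\]
By Lemma~\ref{lemma_chains}, for all but finitely many $\delta$ the difference $y(\delta)-y_0(\delta)$ is the sum of $h(s)$ over the points $(x,s)\in\delta\cap R$ with $x_A<x<x_B$.

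\subsection{Transfer matrices}\label{ssec_transfer}

The heights $A^l(\eta_j)$, with $0\leq l\leq j$ and $1\leq j\leq J$, cut $[0,1]$ into intervals that we call {\it cells}. The function $h$ is constant on each cell. The preimage of a cut point under a letter is again a cut point, or is empty. Hence each letter $\ell$ maps each cell $C$ into a single cell, denoted by $\ell C$. Three cells are distinguished:
\[
C_-=[0,\xi_J),\qquad C_0=(\xi_1,\eta_J),\qquad C_+=(\eta_1,1].
\]
If $\ell\neq A,B$, then $\ell C$ does not depend on $C$ and is one of these three. We call it $C_\ell$.

Similarly, $x_A$ and $x_B$ cut $R$ into a left, a central and a right {\it column}, and each $g_\ell^{-1}$ maps each column into a single column. For $\ell=A$, the left column goes into itself and the other two go into the central one. For $\ell=B$, the right column goes into itself and the other two go into the central one. For any other letter, all three go into the column containing its vertical strip.

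Form a directed graph whose vertices are the pairs $(p,C)$ of a column and a cell. It has an edge labelled $\ell$ from $(p,C)$ to $(p',\ell C)$ whenever $g_\ell^{-1}$ maps $p'$ into $p$. The weight of this edge is $w(\ell)+h(C)$ if $p$ is the central column, and $w(\ell)$ otherwise. Every vertex has at least two outgoing edges.

\begin{lemma}\label{lemma_coding}
Up to finitely many exceptions on either side, the periodic orbits $\delta$ meeting $R$ correspond bijectively to the primitive cycles of this graph. The weight of the cycle is $y(\delta)$, and the weights of its letters add up to $y_0(\delta)$.
\end{lemma}

\begin{proof}
Consider a cycle, and the periodic point determined by its sequence of letters. The maps $s\mapsto\ell(s)$ are contractions, and so are the first coordinates of the $g_\ell^{-1}$. Hence each successive return of this point lies in the closure of the corresponding column and cell. The cycle is therefore determined by its letters, unless the orbit is one of $\gamma_A,\gamma_B,\gamma_1,\dots,\gamma_J$. Over each of these there are finitely many primitive cycles, because cells are determined forwards in time and columns backwards. Conversely, any other orbit that avoids the boundary of the partition defines a cycle, by recording its columns and cells. The weights were computed in~\ref{ssec_classes}.
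\end{proof}

The {\it transfer matrix} $Q(z)$ is the square matrix, indexed by the vertices, whose entries are the sums of $z^{\rm weight}$ over the edges joining two given vertices. Sort the letters $\ell\neq A,B$ into nine classes according to their column and to $C_\ell$. The entries of $Q(z)$ are combinations of $1$ and of the nine corresponding series $\sum z^{w(\ell)}$, with Laurent polynomials as coefficients.

These nine series do not depend on $d$, and they are rational functions of $z^K$ with rational coefficients. Indeed, the class of a long letter is determined by a bounded number of its initial and final edges. So each series is a polynomial in $z^K$ plus a finite sum of monomials in $z^K$ times entries of $(1-z^K\mathscr{G})^{-1}$, where $\mathscr{G}$ is the adjacency matrix of the transition graph with the vertex $R$ removed. We regard $Q(z)$ as a matrix of rational functions.

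\section{Proof of Theorem~\ref{thm_main}}

Most of the work goes into (i). We use the notation
\[
z_0=1/\lambda,\qquad \alpha=z^a,\qquad\beta=z^b,\qquad u(n)=\frac{z^n}{1-z^n},
\]
and attach to the sequence $d$ the rational function
\begin{equation}\label{def_Phi}
\Phi(z)=\sum_{j=0}^{J-1}u(d_{j+1})\bigl(1+u(d_j)\bigr)+u(a)u(d_J).
\end{equation}

\subsection{Fixed vectors of the transfer matrix}

\subsubsection{Inside the horseshoe}

\begin{lemma}\label{lemma_inner}
Let $z>0$, $z\neq1$, and let $m,\kappa\in\R$. There is a function $v$ on the set of cells with $v(C_0)=m$ and
\begin{equation}\label{inner}
v(C)=z^{h(C)}\bigl(\alpha\,v(AC)+\beta\,v(BC)+\kappa\bigr)\qquad\text{for all }C
\end{equation}
if, and only if, $\alpha\beta m=\Phi(z)(\alpha\beta m+\kappa)$. In this case $v$ is unique. It is positive if $z<1$ and $m,\kappa>0$.
\end{lemma}

\begin{proof}
Consider the intervals
\[
\Lambda_0=C_0,\quad\Lambda_l=(\xi_{l+1},\xi_l),\quad\Lambda_J=C_-,\qquad
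H_0=C_+,\quad H_l=(\eta_{l+1},\eta_l),\quad H_J=C_0,
\]
where $0<l<J$. Each $H_l$ is a cell, and every other cell lies in some $\Lambda_l$. For $0\leq l\leq J$ we have
\[
h|_{\Lambda_l}=\nu_l,\qquad h|_{H_l}=\nu_0-\nu_l,\qquad B(\Lambda_l)\subset H_l,\qquad B(H_l)\subset H_0 .
\]
Let $s\in H_j$ and $1\leq l\leq J$. Then $A^l(s)<\xi_l$ exactly when $s<\eta_l$, that is, when $l\leq j$. Moreover, $A^l(s)$ lies above $\xi_{l+1}$, and $A^{l+1}(s)$ lies below $\xi_l$. Therefore the points $A(s),A^2(s),\dots$ visit successively
\begin{equation}\label{itinerary}
\Lambda_1,\dots,\Lambda_j,\ \Lambda_j,\Lambda_{j+1},\dots,\Lambda_J,\ \Lambda_J,\dots
\end{equation}
where the first group is empty if $j=0$.

Take numbers $m_0,\dots,m_J$, and replace $v(BC)$ in~\eqref{inner} by $m_l$ whenever $BC=H_l$. Under $A$ every cell eventually reaches $C_-$ and stays there, so the modified system has a unique solution $v$. It solves~\eqref{inner} exactly when $v(H_j)=m_j$ for all $j$. Put
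\[
q_l=\beta m_l+\kappa,\quad\pi_l=\alpha^lz^{\nu_1+\dots+\nu_l},\quad\sigma_j=\sum_{l=0}^j\pi_lq_l,\quad\sigma=\sigma_{J-1}+\frac{\pi_Jq_J}{1-\alpha},
\]
with $\pi_0=1$ and $\sigma_{-1}=0$. We have $v(C_-)=q_J/(1-\alpha)$. Following~\eqref{itinerary}, we find that the conditions $v(H_j)=m_j$ read
\begin{equation}\label{eq_m}
m_j=z^{\nu_0-\nu_j}\sigma_j+\alpha z^{\nu_0}(\sigma-\sigma_{j-1}),\qquad0\leq j\leq J.
\end{equation}
For $j=J$ the right-hand side equals $z^{\nu_0}\sigma$.

We may use $\sigma_0,\dots,\sigma_{J-1},\sigma$ as unknowns in place of the $m_j$. Note that
\[
\beta z^{\nu_0-\nu_j}\pi_j=z^{d_j},\qquad\alpha\beta z^{\nu_0}\pi_j=z^{d_{j+1}},\qquad\beta\pi_jm_j=\sigma_j-\sigma_{j-1}-\pi_j\kappa .
\]
Multiply~\eqref{eq_m} by $\beta\pi_j$, and set $r=\sigma+\kappa/(\alpha\beta z^{\nu_0})$. We get the equivalent system
\begin{equation}\label{eq_sigma}
(1-z^{d_j})\sigma_j-(1-z^{d_{j+1}})\sigma_{j-1}=z^{d_{j+1}}r,\qquad0\leq j\leq J.
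\end{equation}
After division by $(1-z^{d_j})(1-z^{d_{j+1}})$, the equations with $j<J$ telescope. They are equivalent to
\begin{equation}\label{telescope}
\frac{\sigma_j}{1-z^{d_{j+1}}}=r\sum_{i=0}^ju(d_{i+1})\bigl(1+u(d_i)\bigr),\qquad0\leq j<J.
\end{equation}
In the equation with $j=J$, substitute $\sigma_J=(1-\alpha)\sigma+\alpha\sigma_{J-1}$ and $z^{d_{J+1}}=\alpha z^{d_J}$. It becomes
\[
\sigma=\frac{\sigma_{J-1}}{1-z^{d_J}}+r\,u(a)u(d_J).
\]
So the whole system is equivalent to~\eqref{telescope} together with $\sigma=\Phi(z)r$. Since $m=m_J=z^{\nu_0}\sigma$, this proves the criterion and uniqueness.

If $z<1$ and $m,\kappa>0$, then $\sigma,r>0$, and~\eqref{telescope} gives $0<\sigma_j<\sigma$ for $0\leq j<J$. Hence also $\sigma_J>0$. By~\eqref{eq_m} all the $m_j$ are positive, and therefore so is $v$.
\end{proof}

\subsubsection{The rest of the flow}

\begin{lemma}\label{lemma_outer}
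If $K$ is large enough, then there are a rational function $G\in\Q(z)$ and a finite set $\mathscr{E}\subset(0,\infty)$, both independent of $d$, with the following properties.
\begin{itemize}
\item[(a)] On $(0,z_0]$ the series defining $Q(z)$ converge, $\det(1-z^K\mathscr{G})\neq0$, and $c_1z^{a+b}\leq G(z)<1$ for some $c_1>0$.
\item[(b)] If $z\in(0,z_0]$ and $\Phi(z)=G(z)$, then $Q(z)$ fixes a positive vector.
\item[(c)] If $z\in(0,\infty)\setminus\mathscr{E}$, then $z\neq1$, $Q(z)$ is finite and $\det(1-z^K\mathscr{G})\neq0$. If in addition $\det(1-Q(z))=0$, then $\Phi(z)=G(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
A vector consists of three functions $v^-,v,v^+$ on the set of cells, one for each column. Let $t^-$, $t^0$, $t^+$ be the sums of
\[
z^{w(\ell)}\,(v^-+v+v^+)(C_\ell)
\]
over the letters $\ell\neq A,B$ in the left, central and right column. The vector is fixed by $Q(z)$ when, for all $C$,
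\begin{gather*}
v^-(C)=\alpha\,v^-(AC)+t^-,\qquad v^+(C)=\beta\,v^+(BC)+t^+,\\
v(C)=z^{h(C)}\bigl(\alpha\,(v+v^+)(AC)+\beta\,(v+v^-)(BC)+t^0\bigr).
\end{gather*}
Let $z\neq1$. Iterating $A$ leads to the fixed cell $C_-$, and iterating $B$ leads to the fixed cell $C_+$. So the first line says that $v^-$ and $v^+$ are the constants $t^-/(1-\alpha)$ and $t^+/(1-\beta)$. The second line is then~\eqref{inner} with $\kappa=\alpha v^++\beta v^-+t^0$.

Write $m=v(C_0)$. The function $h$ vanishes on $C_\pm$, so~\eqref{inner} implies
\[
v(C_-)=\frac{\beta m+\kappa}{1-\alpha},\qquad v(C_+)=\frac{\alpha m+\kappa}{1-\beta}.
\]
Substitute these values into $t^-,t^0,t^+$. We see that the vector is fixed if, and only if, $v$ solves~\eqref{inner}, the functions $v^\pm$ are constant, and $\mathbf u=(v^-,v^+,\kappa)$ satisfies an equation
\begin{equation}\label{outer}
\mathbf u=E(z)\mathbf u+m\,\mathbf e(z).
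\end{equation}
The entries of the $3\times3$ matrix $E$ and of the vector $\mathbf e$ are rational functions of $z^K$ over $\Q$, which depend neither on $d$ nor otherwise on $K$. They vanish at $0$ and have non-negative Taylor coefficients. The first two entries of $\mathbf e$ are non-zero, because there are letters to the left of $A$ and to the right of $B$.

Choose $K$ so large that on $(0,z_0]$ all these series converge, and $E(z)$ and $z^K\mathscr{G}$ have norm less than $1/2$. Let $\epsilon(z)$ be the third entry of $(1-E(z))^{-1}\mathbf e(z)$, and set
\[
G=\frac{\alpha\beta}{\alpha\beta+\epsilon}.
\]
On $(0,z_0]$ the vector $(1-E)^{-1}\mathbf e$ is positive and bounded, which gives (a). If moreover $\Phi(z)=G(z)$, take $m=1$ and solve~\eqref{outer}. Then $\kappa=\epsilon(z)$, and Lemma~\ref{lemma_inner} provides a positive $v$. This gives (b).

Let $\mathscr{E}$ consist of $1$, the positive poles of the nine series, and the positive zeros of $\det(1-z^K\mathscr{G})$, $\det(1-E)$ and $\alpha\beta+\epsilon$. Let $z\notin\mathscr{E}$, and consider a non-zero fixed vector. Then $m\neq0$, for otherwise $\mathbf u=0$ by~\eqref{outer}, and $v=0$ by uniqueness in Lemma~\ref{lemma_inner}. Since $\kappa=\epsilon(z)m$, the same lemma gives $\Phi(z)=G(z)$.
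\end{proof}

We fix such a $K$. This also fixes $a$, $b$ and $G$.

\subsection{From a root to a Birkhoff section}

\begin{lemma}\label{lemma_section}
Suppose that the class $y$ in~\eqref{def_y} is primitive, and that $\Phi(z_1)=G(z_1)$ for some $z_1\in(0,z_0]$. Then $y$ is dual to a Birkhoff section with stretch factor $1/z_1$. If $1/z_1\notin\mathscr{E}$, then also $\Phi(1/z_1)=G(1/z_1)$.
\end{lemma}

\begin{proof}
Let $V$ be a positive vector fixed by $Q(z_1)$. To an edge from a vertex $i$ to a vertex $i'$ assign the number $z_1^{\rm weight}\,V(i')/V(i)$. These numbers add up to $1$ over the edges leaving $i$. There are finitely many vertices, each with at least two outgoing edges, so the numbers are bounded above by a constant less than $1$. The number of an edge labelled $\ell$ is also at most a constant times $z_1^{w(\ell)}$. Hence there is $c\in(0,1)$ such that it is always at most $z_1^{c\,w(\ell)}$. Multiplying along a cycle with letters $\ell_1,\dots,\ell_n$, we obtain
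\begin{equation}\label{cycle_bound}
\text{weight of the cycle}\ \geq\ c\sum_iw(\ell_i)\ \geq\ cn .
\end{equation}
By Lemma~\ref{lemma_coding}, $y(\delta)\geq c\,y_0(\delta)$ for all but finitely many $\delta$ that meet $R$. For all but finitely many of the other orbits, $y(\delta)=y_0(\delta)$. In view of~\eqref{base_positive}, Lemma~\ref{lemma_measures} and Theorem~\ref{thm_SFS} provide a Birkhoff section dual to $y$.

Let $f$ be its collapsed return map, and let $f_*$ be the action of $f$ on the first homology. The stretch factor of $f$ is the leading eigenvalue of $f_*$, see~\cite[Theorem~5.3]{mcmullen}. Write $\doteq$ for equality up to a rational function whose zeros and poles are roots of unity. An orbit $\delta\subset M\setminus L$ gives a periodic orbit of $f$ with period $y(\delta)$. Since $f$ preserves the orientations of its foliations, its non-singular periodic points have index $-1$ for every iterate that fixes them. So the Lefschetz formula gives, for small $z$,
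\[
\det(1-zf_*)\doteq\prod_{\delta\subset M\setminus L}\bigl(1-z^{y(\delta)}\bigr).
\]

Now let $0<z<z_1$. By~\eqref{cycle_bound} we have $\tr\,Q(z)^n\leq(z/z_1)^{cn}\,\tr\,Q(z_1)^n$. The last trace is bounded in $n$, because $Q(z_1)$ is conjugate to a stochastic matrix. It follows that $\det(1-Q(z))$ is the convergent product of $1-z^{\rm weight}$ over the primitive cycles. In particular, it is non-zero. In the same way, the orbits that miss $R$ contribute $\det(1-z^K\mathscr{G})$. The finitely many exceptional orbits and cycles have positive weights, and we arrive at an identity of rational functions
\begin{equation}\label{zeta}
\det(1-zf_*)\doteq\det(1-z^K\mathscr{G})\,\det(1-Q(z)).
\end{equation}
The right-hand side has no zeros in $(0,z_1)$, and it vanishes at $z_1$. Hence the stretch factor is $1/z_1$.

Since $f_*$ is symplectic, the left-hand side of~\eqref{zeta} also vanishes at $1/z_1$. The last assertion now follows from Lemma~\ref{lemma_outer}(c).
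\end{proof}

\subsection{Proof of (i)}

\subsubsection{A symmetric form of the equation}

For positive integers $n,n'$ set
\[
\tau(n,n')=u(n)u(n')+\frac{u(n)+u(n')}{2}=\frac{z^n+z^{n'}}{2(1-z^n)(1-z^{n'})}.
\]
This function is invariant under $z\mapsto1/z$, and
\[
\tau(n,n)=1/\Delta_n,\qquad\text{where}\quad\Delta_n=z^n+z^{-n}-2 .
\]
Add $\frac12(u(a)+u(b))$ to $\Phi$ and to $G$, and call the results $\widehat\Phi$ and $\widehat G$. Since $u(d_{j+1})(1+u(d_j))=\tau(d_j,d_{j+1})+\frac12(u(d_{j+1})-u(d_j))$, formula~\eqref{def_Phi} gives
\begin{equation}\label{Phi_hat}
\widehat\Phi=\tau(d_0,d_1)+\dots+\tau(d_{J-1},d_J)+\tau(d_J,a).
\end{equation}
In particular, $\widehat\Phi(z)=\widehat\Phi(1/z)$.

For integers $D>N>a+b$ and $k\geq0$, consider the sequence
\[
d=(b,\ N,\ N,\ N+1,\ \underbrace{D,\dots,D}_{k+1}\,).
\]
It has $n_2=-1$, so the class $y$ is primitive. Denote its function $\Phi$ by $\Phi_{D,k}$. By~\eqref{Phi_hat},
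\begin{equation}\label{linear}
\Phi_{D,k}=\Phi_{D,0}+k/\Delta_D .
\end{equation}
By~\eqref{def_Phi}, at $z_0$ we have $\Phi_{D,0}\leq5u(N)(1+u(1))$, and this bound tends to $0$ as $N\to\infty$. We fix $N$ so large that
\begin{equation}\label{N_large}
\Phi_{D,0}(z_0)<G(z_0)\qquad\text{for all }D>N.
\end{equation}

\begin{lemma}\label{lemma_reciprocity}
$\widehat G(z)=\widehat G(1/z)$.
\end{lemma}

\begin{proof}
Take $D=N+1$. For each $k$ we have $\Phi_{D,k}(z)=O(z^N)$ as $z\to0$, so $\Phi_{D,k}<G$ for small $z>0$ by Lemma~\ref{lemma_outer}(a). For large $k$ we have $\Phi_{D,k}(z_0)>G(z_0)$ by~\eqref{linear}. Hence for every large $k$ there is $\zeta_k\in(0,z_0)$ with $\Phi_{D,k}(\zeta_k)=G(\zeta_k)$. By~\eqref{linear} these numbers are pairwise distinct, so $1/\zeta_k\notin\mathscr{E}$ for all but finitely many $k$. For those $k$, Lemma~\ref{lemma_section} gives
\[
\widehat G(1/\zeta_k)=\widehat\Phi_{D,k}(1/\zeta_k)=\widehat\Phi_{D,k}(\zeta_k)=\widehat G(\zeta_k).
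\]
Two rational functions that agree at infinitely many points are equal.
\end{proof}

\subsubsection{Solving the equation}

From now on all functions are evaluated at $z_0$. The Galois automorphism of the quadratic field $\Q(\lambda)$ exchanges $z_0$ and $1/z_0$. Hence the numbers $\tau(n,n')$ and $\Delta_n$ are rational, and so is $\widehat G$ by Lemma~\ref{lemma_reciprocity}. Let $q$ be a positive integer such that $q\rho\in\Z$, where
\[
\rho=\widehat G-\tau(b,N)-\tau(N,N)-\tau(N,N+1).
\]
The number $\lambda$ is a unit of the ring $\Z[\lambda]$, and the proper quotients of this ring are finite. So we can choose $D>N$ such that
\[
\lambda^D\equiv1\quad\text{modulo}\quad2q\,(\lambda^a-1)(\lambda^{N+1}-1).
\]
Then $\Delta_D=\lambda^{-D}(\lambda^D-1)^2$ is divisible by $q$ in $\Z[\lambda]$. Moreover,
\[
\Delta_D\,\tau(n,D)=\frac{(\lambda^D-1)(1+\lambda^{n-D})}{2(\lambda^n-1)}\in\Z[\lambda]\qquad\text{for }n=a\text{ and }n=N+1 .
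\]
Therefore the rational number
\[
k=\Delta_D\,(G-\Phi_{D,0})=\Delta_D\bigl(\rho-\tau(N+1,D)-\tau(D,a)\bigr)
\]
is an algebraic integer, and hence an integer. It is positive by~\eqref{N_large}. By~\eqref{linear}, $\Phi_{D,k}(z_0)=G(z_0)$. Lemma~\ref{lemma_section} now yields a Birkhoff section with stretch factor $\lambda$, and (i) is proved.

\subsection{Proof that (i) $\Rightarrow$ (ii)}

Let $f:\Sigma\to\Sigma$ be the collapsed return map of the section given by (i). By Theorem~\ref{thm_FR} there is a branched covering $\Pi:\Sigma\to\T^2$ with $\Pi\circ f=P\circ\Pi$. Let $F\subset\T^2$ be the image of the set of singular points and collapsed boundary circles. Then $F$ is finite and $P$-invariant, and $\Pi^{-1}(F)$ is finite and $f$-invariant. The restriction $\Sigma\setminus\Pi^{-1}(F)\to\T^2\setminus F$ is a finite covering that intertwines $f$ and $P$. It induces a finite covering between the mapping tori which commutes with the suspension flows. The first of these flows is orbit equivalent to $\phi^t$ on the complement of a link of periodic orbits. This proves (ii). \qed

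\subsection{Proof of Corollary~\ref{cor_main}}

Every transitive Anosov flow lifts to a connected cover of degree at most four on which its invariant bundles are orientable. The lift is again transitive, because its periodic orbits are dense. So it is enough to prove the second assertion.

Apply Theorem~\ref{thm_main}(ii) to both flows with $P=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Delete the union of the two links from $M_P$, and delete its preimages from the two manifolds. We obtain two finite coverings with the same base. A connected component of their fibre product is the required common cover. \qed

\appendix

\section{A version of the Franks-Rykken theorem}

The following is the theorem of~\cite{FR}, with the toral automorphism prescribed.

\begin{theorem}\label{thm_FR}
Suppose that
\begin{itemize}
\item $f$ is a pseudo-Anosov homeomorphism of a closed connected oriented surface $\Sigma$,
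\item its invariant foliations are orientable, and $f$ preserves their orientations,
\item its stretch factor $\lambda$ is an eigenvalue of $P\in SL(2,\Z)$.
\end{itemize}
Then there is a finite covering $\Pi:\Sigma\to\T^2$, branched only at singular points, such that $\Pi\circ f=P\circ\Pi$.
\end{theorem}

\begin{proof}
The measured foliations are given by closed $1$-forms $\omega_+$ and $\omega_-$, the real and imaginary parts of an abelian differential, and $f^*\omega_\pm=\lambda^{\pm1}\omega_\pm$. The eigenvalue $\lambda$ of $f^*$ on $H^1(\Sigma;\R)$ is simple by~\cite[Theorem~5.3]{mcmullen}. So is $\lambda^{-1}$, because $f^*$ is symplectic. Hence the classes of $\omega_\pm$ span the kernel of $(f^*)^2-(\tr\,P)f^*+1$, which is a rational plane.

Two rational $2\times2$ matrices with the same irreducible characteristic polynomial are conjugate over $\Q$. Therefore the span of $\omega_\pm$ has a basis $\omega_1,\omega_2$ with rational periods such that $f^*\omega_i=\sum_jP_{ij}\omega_j$. After multiplying by an integer, we may assume that the periods are integers. Integrating $(\omega_1,\omega_2)$ defines a map $\Pi_0:\Sigma\to\T^2$. It is a local homeomorphism away from the singular points, and near each of them it is topologically a power map of the disk. So it is a finite branched covering.

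The difference $\Pi_0\circ f-P\circ\Pi_0$ is a constant $c\in\T^2$. Since $\det(P-1)\neq0$, there is $c'\in\T^2$ with $(P-1)c'=c$. The map $\Pi=\Pi_0+c'$ has the required properties.
\end{proof}

\end{document}
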